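# Sharp Vapnik–Chervonenkis inequalities for real-valued functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The relative deviation inequality of Vapnik and Chervonenkis interpolates between the rates $1/n$ and $1/\sqrt n$. Its extensions to general real-valued classes, which use a margin or a smooth loss, have carried extra logarithmic factors. We determine both sharp forms. With a margin, the classical inequality holds unchanged, with the fat-shattering dimension in place of the VC dimension. This gives the optimal margin bound for boosting over any VC class. For smooth losses, the correct factor in front of the squared Rademacher complexity is $\log^2 n$: we prove the upper bound and construct a class that attains it. With sequential Rademacher complexity the correct factor is $\log n$. As an application, $O(kN\log^2N)$ random Pauli measurements give a restricted isometry on $N\times N$ matrices of rank $k$.

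## 1. Background and results

Let $P_n$ be the empirical measure of $n$ independent samples from $P$. The letters $C,c$ denote positive absolute constants, and $\varepsilon_i$ are independent uniform signs. Classes are nonempty and satisfy the usual measurability conditions. For $d\ge1$, $q\in[0,1]$ and $\delta\in(0,1)$, put

$$\Gamma_\kappa(d,q)=\frac1n\Big[d\Big(1+\log_+\min\Big\{\frac1q,\frac nd\Big\}\Big)^{\kappa}+\log\frac1\delta\Big].$$

Consider a class of sets of VC dimension $d$. The inequality of Vapnik and Chervonenkis [VC], as refined in [LLS, P], says that with probability $1-\delta$ every set $A$ in the class satisfies

$$\sqrt{P(A)}\le\sqrt{P_n(A)}+C\sqrt{\Gamma_1(d,P_n(A))}.\tag{1}$$

Panchenko [P] extended it to real-valued classes with a finite entropy integral. For large classes, such as balls of Hilbert spaces, a rate near $1/n$ is impossible for $Pf$ itself [SST, §3]. It becomes possible with a margin or a smooth loss. We find the exact analogue of (1) in both cases.

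We use the worst-case Rademacher complexity

$$R_m(F)=\sup_{z_1,\dots,z_m}\frac1m\mathbb E\sup_{f\in F}\sum_{i\le m}\varepsilon_if(z_i),\qquad D_n(F)=\max_{m\le n}mR_m(F)^2,\qquad D(F)=\sup_nD_n(F).$$

Repeating each of $m$ points $\lfloor n/m\rfloor$ times and applying Khintchine's and Jensen's inequalities gives $D_n\le4nR_n^2$. The sequential version $D^{\rm seq}(F)$ is defined like $D(F)$, except that $z_i$ may depend on $\varepsilon_1,\dots,\varepsilon_{i-1}$ [RST].

### 1.1 Margins

A *partial class* is a class of functions with values in $\{0,1,\star\}$. Its VC dimension is the largest size of a set on which it realizes every $\{0,1\}$-pattern [AHHM].

**Theorem 1.** Let $F$ be a partial class of VC dimension at most $d$, where $d\ge1$. With probability at least $1-\delta$, for all $f\in F$ and $q\in[0,1]$,

$$P_n(f\ne0)\le q\quad\Longrightarrow\quad\sqrt{P(f=1)}\le\sqrt q+C\sqrt{\Gamma_1(d,q)}.$$

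The same holds with $P$ and $P_n$ interchanged.

For real-valued $f$ and labels $Y\in\{\pm1\}$, write $L(f)=P(Yf(X)\le0)$ and $\hat L_\gamma(f)=P_n(Yf(X)<\gamma)$. The dimension $\mathrm{fat}_\gamma(F)$ is the largest $m$ for which there are points $x_i$ and levels $s_i$, $i\le m$, such that for every sign vector $\varepsilon$ some $f\in F$ has $\varepsilon_i(f(x_i)-s_i)\ge\gamma$ for all $i$.

**Corollary 2.** Let $d\ge\max\{1,\mathrm{fat}_{\gamma/2}(F)\}$. With probability at least $1-\delta$, every $f\in F$ satisfies

$$L(f)\le\hat L_\gamma(f)+C\sqrt{\hat L_\gamma(f)\,\Gamma}+C\Gamma,\qquad\Gamma=\Gamma_1(d,\hat L_\gamma(f)).\tag{2}$$

If $D\ge\max\{1,D(F)\}$, then (2) holds simultaneously for all $\gamma\in(0,1]$ with $d=D/\gamma^2$. In particular, for the convex hull of a $\{\pm1\}$-valued class of VC dimension $v\ge1$, it holds with $d=v/\gamma^2$.

The best earlier bounds known to me are as follows.

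* **Fat-shattering dimension.** The bounds of [Ba, SBWA] have two logarithmic factors. The entropy estimate of [RV] lowers the exponent to $1+\epsilon$, at the price of using the scale $c\epsilon\gamma$.
* **Rademacher complexity.** Koltchinskii and Panchenko [KP] proved the additive bound of order $R_n/\gamma$. The relative version in [SST] has $R_n^2\gamma^{-2}\log^3n$.
* **Voting classifiers over VC classes.** The problem goes back to [SFBL]. The bound of Høgsgaard and Larsen [HL] has $\log x\,(\log\log x)^2$, with $x=n\gamma^2/v$, in place of our logarithm.
* **Special classes.** Larsen and Schalburg [LS] obtained (2) for Euclidean halfspaces, and for finite base classes with the log-cardinality in place of $v$.

Corollary 2 matches the lower bounds for voting classifiers in [GKL], in their parameter range. Additive uniform convergence at the optimal scale is studied in [AMMSW, AHMW], and Zou [Z] determined the agnostic sample complexity of partial classes. I make no claim of novelty for the additive case of Theorem 1, where $q$ is bounded away from zero.

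Theorem 1 cannot be obtained by extending the partial functions to total ones and counting these. Even in dimension one, $n^{(\log n)^{1-o(1)}}$ total functions may be needed on $n$ points [AHHM].

### 1.2 Smooth losses

**Theorem 3.** Let $\phi(x,z)\in[0,1]$ be $1$-Lipschitz in $x\in\mathbb R$. Let $G=\{z\mapsto\phi(f(z),z):f\in F\}$ and $D\ge1$. Assume either

* (a) $D_n(F)\le D$, and set $\kappa=2$; or
* (b) $D^{\rm seq}(F)\le D$, and set $\kappa=1$.

Then, with probability at least $1-\delta$, every $g\in G$ satisfies

$$\Big|\sqrt{Pg^2}-\sqrt{P_ng^2}\Big|\le C\sqrt{\Gamma_\kappa(D,Pg^2)}.$$

If a nonnegative loss $\ell$ has an $H$-Lipschitz derivative, then $\sqrt\ell$ is $\sqrt{H/2}$-Lipschitz. When the losses $\ell_f$, $f\in F$, are at most $b$, part (a) therefore gives

$$\Big(\sqrt{P\ell_f}-\sqrt{P_n\ell_f}\Big)^2\le C\Big(HR_n^2+\frac bn\Big)\log^2(en)+\frac{Cb\log(1/\delta)}n .$$

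The theorem of Srebro, Sridharan and Tewari [SST, Theorem 1] has $\log^3n$. One might expect from (1) that a single logarithm is the truth. It is not.

**Theorem 4.** For all integers $d\ge1$ and $n\ge Cd$, there are a distribution $P$ and a finite class $F\ni0$ of $[0,1]$-valued functions, with $D(F)\le36d$, for which the following holds. With probability at least $1/2$, some $f\in F$ has

$$P_nf^2=0\qquad\text{and}\qquad Pf^2\ge c\,\frac dn\log^2\frac nd .$$

Thus (a) is sharp, already for an empirical risk minimizer in noiseless least squares. Theorem 4 is not a lower bound for every learning algorithm.

The single logarithm in (b) and in Theorem 1 is also necessary. Indicators of sets of at most $d$ points have VC dimension and $D^{\rm seq}$ at most $d$. For a suitable uniform distribution, such a set of mass $c(d/n)\log(n/d)$ is typically missed by the sample.

**Corollary 5.** Let $0<\eta<1$ and $1\le k\le N$. Each statement below holds with probability at least $1-\delta$.

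(i) Let $a_i\in\mathbb C^N$ be i.i.d., with $\mathbb Ea_ia_i^*=I$ and $\|a_i\|_\infty\le K$. If
$$n\ge C\eta^{-2}K^2k\,[\log(eK^2k)\log(eN/k)+\log(1/\delta)],$$
then $\big|\frac1n\sum_i|\langle a_i,x\rangle|^2-\|x\|_2^2\big|\le\eta\|x\|_2^2$ for all $k$-sparse $x$.

(ii) Let $N\ge2$ be a power of two, and let $W_i$ be independent uniform $N\times N$ Pauli matrices. If
$$n\ge C\eta^{-2}kN\,[\log N\log(eN/k)+\log(1/\delta)],$$
then $\big|\frac Nn\sum_i\operatorname{tr}(W_iX)^2-\|X\|_F^2\big|\le\eta\|X\|_F^2$ for all Hermitian $X$ of rank at most $k$.

For subsampled Fourier and Hadamard matrices and fixed $\eta$, the order in (i) was recently obtained by Burstein, Iosevich and Krause [BIK], improving [HR]. Their bound is $\eta^{-5}k\log(2k/\eta)\log(2eN/k)$, and they remark that $\eta^{-5}$ can be replaced by $\eta^{-2}\log(2/\eta)$. Part (i) removes all logarithms of $1/\eta$. Part (ii) improves Liu's bound $kN\log^6N$ [Li].

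At fixed $\eta$, the order in (i) is optimal for Walsh matrices in the range of [BLLMR]. Their result also shows that (ii) is optimal for $N^c\le k\le N^{1-c}$. Indeed, a diagonal $X$ is seen only by the diagonal Pauli matrices, which are the Walsh functions and form a $1/N$ fraction of all Pauli matrices.

**Ideas used.** One-inclusion prediction is due to [HLW]; for its use with partial classes see [AHHM]. Describing a function through a random subsample is in the spirit of Haussler's packing proof [H]. Splitting a square into levels follows Bourgain and Haviv–Regev; see [HR]. Counting the steps of entropic mirror descent is the method of [BIK], and the descent in §3.3 is an abstract version of it, with a Burkholder-type potential.

## 2. Proof of Theorem 1

We use a counting fact. For $x\ge1$,

$$\text{a set of size at most }mx\text{ has at most }(ex)^m\text{ subsets of size at most }m.\tag{3}$$

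Indeed, their number is at most $x^m(1+1/x)^{mx}$.

**Lemma 6.** For a partial class $F$ of VC dimension at most $d$ on a finite set, there is a deterministic $\{0,1\}$-valued prediction rule with the following property. Let $f\in F$ and $A\subseteq\{f\ne\star\}$, and let $S$ contain each point independently with probability $p$. Given only $S\cap A$ and its labels, the rule makes at most $d/p$ errors on $A\setminus S$ in expectation.

*Proof.* On each subset $I$, the $\star$-free patterns of $F$ form an ordinary class of dimension at most $d$. The one-inclusion theorem [HLW] gives a rule that predicts each label in $I$ from the others and makes at most $d$ errors on any such pattern. To predict at $i$, use this rule with $I$ equal to the training set together with $i$. Predict $0$ if no pattern fits.

For $i\in A$, let $E_i$ be the event of an error at $i$ after training on $(S\cap A)\setminus\{i\}$. It is independent of $\{i\in S\}$, and $\sum_{i\in S\cap A}1_{E_i}\le d$. Hence $p\sum_{i\in A}\mathbb P(E_i)\le d$. ∎

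Now let $F\subseteq\{0,1,\star\}^{2n}$ have dimension at most $d$. Let $\sigma_1,\dots,\sigma_n$ be independent uniform bits, and put $\sigma_{n+i}=1-\sigma_i$. Define

$$a(f)=\#\{i:\sigma_i=1,\ f_i=1\},\qquad b(f)=\#\{i:\sigma_i=0,\ f_i\ne0\}.$$

**Proposition 7.** Let $0<k\le n$, $u\ge0$ and $\Lambda=d\log(en/k)+u$. With probability at least $1-2e^{-u}$, every $f\in F$ with $a(f)\le k$ satisfies $a(f)-b(f)\le C\sqrt{k\Lambda}$.

Write $\mathrm{Ag}(h)=\{i:h_i=\sigma_i\}$, so that $a(f)-b(f)=|\mathrm{Ag}(f)|-|\mathrm{Ag}(0)|$. We build total functions $h_0=0,h_1,h_2,\dots$ that make fewer and fewer errors on $\mathrm{Ag}(f)$. We stop as soon as one of them agrees with $\sigma$ as often as $f$ does. Until then, $\mathrm{Ag}(h_j)$ is necessarily close to $\mathrm{Ag}(f)$. So the next training set is cheap to describe, however many stars $f$ has.

*Proof.* **Parameters.** For $j\ge0$, put

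$$k_j=64^{-j}k,\quad s_j=2^{j+4},\quad p_j=\frac{2ds_j}{k_{j+1}}=\frac{2^{j+11}d}{k_j},\quad m_j=2s_jp_jk_j=2^{2j+16}d.$$

Let $J$ be the first $j$ with $k_j<2^{11}8^j\Lambda$. Then $k_J^2\le2^{11}k\Lambda$, and $p_j\le1$ for $j<J$.

For $j<J$, let $S_j$ contain each pair $\{i,n+i\}$ independently with probability $p_j$. These sets are independent of each other and of $\sigma$. Write $S_{\le j}=S_0\cup\dots\cup S_j$.

**Decoding.** Given *messages* $M_j\subseteq S_j$, set $h_0=0$ and recursively

$$T_j=(S_j\cap\mathrm{Ag}(h_j))\,\triangle\,M_j .$$

Define $h_{j+1}\in\{0,1\}^{2n}$ as follows:

* on $T_j$ it equals $\sigma$;
* on $S_{\le j}\setminus T_j$ it equals $h_j$;
* elsewhere it is the prediction of Lemma 6, trained on $T_j$ with labels $\sigma$.

We apply the lemma separately to the two halves of $\{1,\dots,2n\}$, since sampling is independent within each half.

For fixed sets and messages, $h_j$ and $h_{j+1}$ depend on $\sigma$ only through its restriction to $S_{\le j}$. Let

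$$B_j=\{i\notin S_{\le j}:h_{j+1}(i)\ne h_j(i)\},\qquad G_j=|B_j\cap\mathrm{Ag}(h_{j+1})|-|B_j\cap\mathrm{Ag}(h_j)|.$$

Inside $S_{\le j}$ the two functions can differ only on $M_j$. Therefore

$$|\mathrm{Ag}(h_{j+1})|-|\mathrm{Ag}(h_j)|\le G_j+|M_j|.\tag{4}$$

Given $\sigma$ on $S_{\le j}$, the variable $G_j$ is a Rademacher sum over the remaining pairs, with variance at most $2|B_j|$. Hoeffding's inequality gives $\mathbb P(G_j>2\sqrt{|B_j|\ell})\le e^{-\ell}$.

Call $(M_0,\dots,M_j)$ *admissible* if $|M_l|\le m_l$ and $|S_l|\le m_ln/k_l$ for all $l\le j$. By (3), the logarithm of the number of admissible sequences is at most

$$\sum_{l\le j}m_l\log(en/k_l)\le C8^jd\log(en/k).$$

Take $\ell_j=C_18^j\Lambda$, with $C_1$ a large absolute constant. By a union bound, outside an event $\mathcal E$ of probability at most $e^{-u}$,

$$G_j\le2\sqrt{|B_j|\ell_j}\qquad\text{for all }j<J\text{ and all admissible messages.}\tag{5}$$

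**Encoding.** Fix $\sigma$, and fix $f$ with $a(f)\le k$. Put $A=\mathrm{Ag}(f)$ and choose

$$M_j=S_j\cap(A\,\triangle\,\mathrm{Ag}(h_j)).$$

Then $T_j=S_j\cap A$. By induction, $h_{j+1}=\sigma$ on $A\cap S_{\le j}$. Let $e_j=|A\setminus\mathrm{Ag}(h_j)|$. We have $e_0=a(f)\le k_0$, and Lemma 6 gives $\mathbb Ee_{j+1}\le2d/p_j=k_{j+1}/s_j$.

The function $h_j$ is independent of $S_j$. So, by Markov's inequality, each of

$$e_{j+1}\le k_{j+1},\qquad|S_j|\le2ns_jp_j=m_jn/k_j,\qquad|M_j|\le s_jp_j|A\,\triangle\,\mathrm{Ag}(h_j)|\tag{6}$$

fails with probability at most $1/s_j$. Since $3\sum_j1/s_j=3/8$, all of them hold for all $j<J$ with probability at least $1/2$ over the sets.

**Summing the gains.** Suppose that (5) and (6) hold. Let $\tau$ be the first $j\le J$ with $|\mathrm{Ag}(h_j)|\ge|A|$, or $\tau=J$ if there is none. In either case $|A|\le|\mathrm{Ag}(h_\tau)|+k_J$. For $j<\tau$,

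$$|\mathrm{Ag}(h_j)\setminus A|<e_j\le k_j .$$

Hence $|M_j|\le m_j$, and the messages before time $\tau$ are admissible.

Each point of $B_j\cap\mathrm{Ag}(h_j)$ lies in $\mathrm{Ag}(h_j)\setminus A$ or in $A\setminus\mathrm{Ag}(h_{j+1})$. There are at most $2k_j$ such points, so $|B_j|\le G_j+4k_j$. By (5),

$$G_j\le4\ell_j+4\sqrt{k_j\ell_j}.$$

Since $m_j,\ell_j\le C8^j\Lambda$ and $8^j\Lambda\le k_j$, we get

$$G_j+m_j\le C\sqrt{8^jk_j\Lambda}=C8^{-j/2}\sqrt{k\Lambda}.$$

Summing (4) over $j<\tau$ gives $a(f)-b(f)\le C\sqrt{k\Lambda}$.

Consequently, for every $\sigma$ at which the conclusion fails for some $f$, the event $\mathcal E$ has conditional probability at least $1/2$. The set of such $\sigma$ has probability at most $2e^{-u}$. ∎

*Proof of Theorem 1.* We may assume $d\le n$, since otherwise $\Gamma_1\ge1$. For $0\le x\le n$, put $\Lambda(x)=d\log(en/\max\{x,d\})+u$. This function is nonincreasing and at least $1$.

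Apply Proposition 7 with $k=n2^{-l}$ and $u+l$, for all $l\ge0$. With probability at least $1-4e^{-u}$, every $f$ satisfies

$$\sqrt a\le\sqrt b+C_2\sqrt{\Lambda(a)},\qquad a=a(f),\ b=b(f).\tag{7}$$

This is trivial if $a\le\max\{b,d\}$. Otherwise choose $k\in[a,2a)$ and use $\sqrt a-\sqrt b\le(a-b)/\sqrt a$.

Let $P_n'$ be the empirical measure of an independent sample. By exchangeability, (7) holds with the same probability for $a=nP_n'(f=1)$ and $b=nP_n(f\ne0)$.

A binomial variable $B$ satisfies $\mathbb E(\sqrt B-\sqrt{\mathbb EB})^2\le1$. Thus $|\sqrt B-\sqrt{\mathbb EB}|\le2$ with probability at least $3/4$. Suppose the first sample admits $f$ and $q$ with

$$b\le nq,\qquad\sqrt{nP(f=1)}>\sqrt{nq}+(C_2+2)\sqrt{\Lambda(nq)}.$$

With conditional probability at least $3/4$ we then have $\sqrt a>\sqrt{nq}+C_2\sqrt{\Lambda(nq)}$. This contradicts (7), because $\Lambda(a)\le\Lambda(nq)$. Such samples therefore have probability at most $\frac{16}3e^{-u}$.

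For the other direction, suppose the second sample admits $f$ and $q$ with $P(f\ne0)\le q$ and $\sqrt a>\sqrt{nq}+(C_2+2)\sqrt{\Lambda(nq)}$. With conditional probability at least $3/4$ we have $\sqrt b\le\sqrt{nq}+2$, which again contradicts (7). Take $u=\log(11/\delta)$. ∎

*Proof of Corollary 2.* Map $f$ to the partial function that equals $1$ where $yf(x)\le0$, equals $0$ where $yf(x)\ge\gamma$, and equals $\star$ elsewhere. A set shattered by these functions is $\gamma/2$-shattered by $F$, with levels $y\gamma/2$. Theorem 1 gives (2).

If $m$ points are $\gamma/2$-shattered, then $m\gamma/2\le\sqrt{Dm}$. So $\mathrm{fat}_{\gamma/2}\le4D/\gamma^2$. Apply Theorem 1 at each margin $2^{-j}$, $j\ge0$, with confidence parameter $2^{-j-1}\delta$. For $\gamma\in[2^{-j},2^{1-j})$, take $q=\hat L_\gamma(f)$. The extra term $(j+1)\log2$ is at most $CD/\gamma^2$.

Finally, taking convex hulls does not change $D(F)$, and a class of VC dimension $v$ has $D\le Cv$ by the entropy bound of [H] and Dudley's integral. ∎

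## 3. Proof of Theorem 3

The main step is a localized bound on a fixed sample.

**Proposition 8.** Under the assumptions of Theorem 3, for all points $z_1,\dots,z_n$ and all $r\in(0,1]$,

$$\mathbb E\sup\Big\{\sum_i\varepsilon_ig(z_i)^2:\ g\in G,\ \sum_ig(z_i)^2\le rn\Big\}\le C\sqrt{rnD\log^\kappa(e/r)}.$$

It suffices to treat finite subclasses. Let $T\subseteq[0,1]^n$ be a finite set of vectors $(g(z_i))_i$ satisfying the constraint. The contraction principle says that applying $1$-Lipschitz maps to the coordinates does not increase an expected Rademacher supremum. Hence

$$\mathbb E\max_{t\in T}\sum_{i\in I}\varepsilon_it_i\le\sqrt{D|I|}\qquad\text{for all }I\subseteq[n].\tag{8}$$

### 3.1 One level

We use a standard PAC-Bayesian form of the union bound.

**Lemma 9.** Let $\nu$ be a probability distribution on a countable set of messages. For each message $m$, let $Z_m=\max_{w\in W_m}\langle\varepsilon,w\rangle$, where $W_m$ is a finite subset of the centered Euclidean ball of radius $\varrho_m$. (The maximum of the empty set is $-\infty$.) Suppose $\mathbb EZ_m\le\mu_m$. For every $\lambda>0$ and every finitely supported distribution $\rho$ depending on $\varepsilon$,

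$$\mathbb E\int Z_m\,d\rho\le\mathbb E\Big[\int(\mu_m+2\lambda\varrho_m^2)\,d\rho+\lambda^{-1}\mathrm{KL}(\rho\|\nu)\Big].$$

*Proof.* Put $Y_m=\lambda(Z_m-\mu_m)-2\lambda^2\varrho_m^2$. Concentration for Rademacher suprema gives $\mathbb Ee^{Y_m}\le1$ [BLM, proof of Theorem 6.7, with $v=4\varrho_m^2$]. The variational formula for relative entropy gives $\int Y_m\,d\rho\le\mathrm{KL}(\rho\|\nu)+\log\int e^{Y_m}d\nu$. Take expectations and apply Jensen's inequality. ∎

**Lemma 10.** Let $0<\gamma\le1$ and $0<k\le n$. Let $\psi:[0,1]\to[0,\gamma]$ be $1$-Lipschitz and vanish on $[0,\gamma]$. For every $I\subseteq[n]$,

$$\mathbb E\max\Big\{\sum_{i\in I}\varepsilon_i\psi(t_i):\ t\in T,\ \#\{i\in I:t_i>\gamma/2\}\le k\Big\}\le C\sqrt{Dk\log(en/k)}.$$

*Proof.* Put $\theta_l=\gamma(1-2^{-l-1})$ and $k_l=16^{-l}k$. Let $T_l(I)$ consist of the $t\in T$ with at most $k_l$ coordinates in $I$ above $\theta_l$. Define

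$$V_l=\max_I\ \mathbb E\max_{t\in T_l(I)}\sum_{i\in I}\varepsilon_i\psi(t_i)\ \ge0 .$$

We must bound $V_0$. Since $V_l=0$ when $k_l<1$, it suffices to prove

$$V_l\le V_{l+1}+C2^{-l}\sqrt{Dk\log(en/k_l)}.\tag{9}$$

Fix $l$ and $I$. Label a coordinate of $t$ by $0$ if it is at most $\theta_l$, by $1$ if it exceeds $\theta_{l+1}$, and by $\star$ otherwise. By (8), this partial class has dimension at most

$$d:=4D/(\theta_{l+1}-\theta_l)^2=4^{l+3}D/\gamma^2.$$

Note that $\gamma\sqrt{k_ld}=8\cdot2^{-l}\sqrt{Dk}$. If $k_l<64d$, then (9) follows from $V_l\le\gamma k_l$.

Otherwise, sample $S\subseteq I$ at rate $p=64d/k_l$. For $t\in T_l(I)$, train the rule of Lemma 6 on the points of $S$ not labelled $\star$. Let $A$ consist of the ones in $S$ and the predicted ones in $I\setminus S$. By Markov's inequality, with probability at least $1/4$ all of the following hold:

* the rule makes at most $4d/p=k_{l+1}$ errors on points not labelled $\star$;
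* $S$ contains at most $256d$ nonzero labels;
* $|S|\le256dn/k_l$.

In that case $|A|\le2k_l$ and $t\in T_{l+1}(I\setminus A)$. Call a subset of $I$ with these two properties *good for $t$*.

Let $\nu$ be the law of $A$ when $S$ is sampled as above, but its labels are chosen uniformly among the patterns with at most $256d$ nonzero entries. This law does not depend on $t$. By (3), for each $t\in T_l(I)$ the good sets have $\nu$-measure at least $\frac14(2en/k_l)^{-256d}$.

Let $Z_A$ be the maximum of $\sum_{i\in I}\varepsilon_i\psi(t_i)$ over the $t\in T_l(I)$ for which $A$ is good. Splitting the sum between $A$ and $I\setminus A$, and using contraction and (8), gives $\mathbb EZ_A\le\sqrt{2Dk_l}+V_{l+1}$. The coefficient vectors have norm at most $\gamma\sqrt{k_l}$.

Apply Lemma 9, with $\rho$ equal to $\nu$ conditioned on being good for the maximizing $t$. Optimizing $\lambda$ gives

$$V_l\le V_{l+1}+\sqrt{2Dk_l}+C\gamma\sqrt{k_ld\log(en/k_l)},$$

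which implies (9). ∎

### 3.2 A potential

Define

$$\Delta(F)=\sup\ \mathbb E\sup_{f\in F}\sum_s\big(\varepsilon_sa_sf(z_s)-a_s^2\big).$$

The outer supremum is over finite sequences, possibly empty, in which $z_s$ and $a_s\in\mathbb R$ depend on $\varepsilon_1,\dots,\varepsilon_{s-1}$.

**Lemma 11.** $\Delta(F)\le D^{\rm seq}(F)\le4\Delta(F)$.

*Proof.* For the second inequality, take all $a_s$ equal and optimize their value.

For the first, fix a finite $D'>D^{\rm seq}(F)$. By continuity we may assume that all $a_s$ lie in $\beta\mathbb Z$, with $\beta>0$ arbitrarily small. Replace step $s$ by a simple random walk with step size $\beta$, run at the point $z_s$ until it hits $\pm a_s$. The total duration $\tau$ satisfies $\beta^2\mathbb E\tau=\mathbb E\sum_sa_s^2$.

Cut time into blocks of length $m=\lceil D'/\beta^2\rceil$. The supremum over $f$ of the partial sums within a block is a submartingale. By optional stopping, each block that is started contributes at most $\beta\sqrt{D'm}\le\beta^2m$ in conditional expectation. Thus

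$$\mathbb E\sup_f\sum_s\varepsilon_sa_sf(z_s)\le\beta^2m\,\mathbb E\lceil\tau/m\rceil\le\mathbb E\sum_sa_s^2+D'+\beta^2.$$

Let $\beta\to0$ and $D'\downarrow D^{\rm seq}(F)$. ∎

In case (b), choose for each $t\in T$ a vector $x=(f(z_i))_i$ with $t_i=\phi(x_i,z_i)$. Let $\mathcal X$ be the set of these vectors. For $y\in\mathbb R^n$, put

$$\Psi(y)=\sup\ \mathbb E\max_{x\in\mathcal X}\Big[\langle y,x\rangle+\sum_s(\varepsilon_sa_sx_{i_s}-a_s^2)\Big],$$

where the supremum is over finite predictable sequences $(i_s,a_s)$. This function is finite and convex. It satisfies $\Psi(0)\le D$ and $\Psi(y)\ge\langle y,x\rangle$ for $x\in\mathcal X$.

Prepending one step to the sequences shows that $\Psi(y+ae_i)+\Psi(y-ae_i)\le2\Psi(y)+2a^2$. Fix a subgradient $\xi(y)$ at every $y$. Since $\Psi(y-ae_i)\ge\Psi(y)-a\xi_i(y)$, we obtain

$$\Psi(y+ae_i)\le\Psi(y)+a\xi_i(y)+2a^2.\tag{10}$$

### 3.3 Proof of Proposition 8

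Put $\Lambda=\log(e/r)$, $\gamma_j=2^{-j}$ and $J=\lceil\frac12\log_2(1/r)\rceil\le\Lambda$. For $s\in[0,1]$,

$$s^2=\min\{s,\gamma_J\}^2+\sum_{j=1}^J\psi_j(s),\qquad\psi_j(s)=\min\{s,2\gamma_j\}^2-\min\{s,\gamma_j\}^2 .$$

By contraction, the first term contributes at most $2\gamma_J\sqrt{Dn}\le2\sqrt{rnD}$. The function $\psi_j$ is $4\gamma_j$-Lipschitz, is at most $3\gamma_j^2$, and vanishes on $[0,\gamma_j]$. The counts $N_j(t)=\#\{i:t_i>\gamma_j/8\}$ satisfy

$$\sum_j\gamma_j^2N_j(t)\le C\|t\|_2^2\le Crn.\tag{11}$$

For $A\subseteq[n]$ and $k\in[rn,n]$, say that $(A,k)$ *covers $t$ at level $j$* if at most $k$ coordinates of $t$ outside $A$ exceed $\gamma_j/2$. Consider the maximum of $\sum_i\varepsilon_i\psi_j(t_i)$ over the covered $t$. By contraction on $A$, and Lemma 10 for $\psi_j/(4\gamma_j)$ on its complement, its expectation is at most

$$4\gamma_j\sqrt{D|A|}+C\gamma_j\sqrt{D\Lambda k}.$$

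The coefficient vectors have squared norm at most $9\gamma_j^4(|A|+k)$.

For each $t$ and $j$ we will construct a random message, with law $\rho_j$, that determines a pair $(A_j,k_j)$ covering $t$ at level $j$. We will also construct reference laws $\nu_j$, not depending on $t$, such that

$$\sum_j\gamma_j^2(|A_j|+k_j)\le Crn,\qquad\sum_j\gamma_j^2\,\mathrm{KL}(\rho_j\|\nu_j)\le CD\Lambda.\tag{12}$$

Granting this, let $t=t(\varepsilon)$ maximize $\sum_i\varepsilon_it_i^2$. Apply Lemma 9 at level $j$ with $\lambda=\alpha/\gamma_j^2$, where $\alpha=\sqrt{D\Lambda/(rn)}$. This gives

$$\mathbb E\sum_{j,i}\varepsilon_i\psi_j(t_i)\le C\,\mathbb E\sum_j\Big[\gamma_j\sqrt{D|A_j|}+\gamma_j\sqrt{D\Lambda k_j}+\alpha\gamma_j^2(|A_j|+k_j)+\frac{\gamma_j^2}\alpha\mathrm{KL}(\rho_j\|\nu_j)\Big].$$

By (12), Cauchy–Schwarz and $J\le\Lambda$, the first, third and fourth terms sum to at most $C\sqrt{rnD\Lambda}$. The second terms sum to at most $C\Lambda\sqrt{rnD}$, as required in (a). If every $k_j$ equals $rn$, they sum to at most $\sqrt{rnD\Lambda}$, as required in (b). It remains to construct the messages.

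**Case (a).** Take $A_j=\emptyset$. Let $k_j$ be the smallest element of $\mathcal K=\{n,n/2,n/4,\dots\}\cap[rn,n]$ that is at least $N_j(t)$. Let $\nu_j$ be uniform on $\mathcal K$. Then $k_j\le2N_j(t)+2rn$ and $\mathrm{KL}(\rho_j\|\nu_j)=\log|\mathcal K|\le C\Lambda$. So (11) gives (12).

**Case (b).** Take $k_j=rn$, and let $x\in\mathcal X$ correspond to $t$. Start at $y=0$ and process the levels $j=1,\dots,J$ in order, without resetting $y$.

At level $j$, call a coordinate $i$ *bad* if $|x_i-\xi_i(y)|>\gamma_j/8$. While more than $rn$ coordinates are bad, choose one of them uniformly and add $(\gamma_j/32)\operatorname{sign}(x_i-\xi_i(y))$ to $y_i$.

By (10), each update lowers $\Psi(y)-\langle y,x\rangle$ by at least $\gamma_j^2/512$. This quantity is nonnegative and starts at no more than $D$. So the numbers $n_j$ of updates at the various levels satisfy

$$\sum_j\gamma_j^2n_j\le512D.\tag{13}$$

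When level $j$ ends, put $A_j=\{i:\phi(\xi_i(y),z_i)>\gamma_j/4\}$. A coordinate that is not bad has $t_i>\gamma_j/8$ if it lies in $A_j$, and $t_i\le3\gamma_j/8$ otherwise. Thus $(A_j,rn)$ covers $t$, and $|A_j|\le N_j(t)+rn$. With (11), this proves the first part of (12).

The message for level $j$ is the transcript of coordinates, signs and level changes up to the end of that level. It determines $y$, and hence $A_j$. Under $\nu_j$, each step ends the current level with probability $1/2$, and otherwise chooses a uniform coordinate and a uniform sign. The likelihood ratio is at most $2^j(4/r)^{n_1+\dots+n_j}$. By (13),

$$\sum_j\gamma_j^2\big[j\log2+(n_1+\dots+n_j)\log(4/r)\big]\le C+C\Lambda\sum_j\gamma_j^2n_j\le CD\Lambda .$$

Taking expectations proves the second part of (12). ∎

### 3.4 From Proposition 8 to Theorem 3

Let $Z_r=\sup\{|Pg^2-P_ng^2|:g\in G,\ Pg^2\le r\}$. Every $g$ in this supremum has $P_ng^2\le\min\{1,r+Z_r\}$. For any $w_0\in W$,

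$$\mathbb E\sup_{w\in W}|\langle\varepsilon,w\rangle|\le2\,\mathbb E\sup_{w\in W}\langle\varepsilon,w\rangle+\|w_0\|_2.$$

So symmetrization, Proposition 8 and Jensen's inequality give

$$\mathbb EZ_r\le C\sqrt{(r+\mathbb EZ_r)\,D\log^\kappa(e/r)/n}.$$

Bousquet's inequality [BLM, Theorem 12.5] gives $Z_r\le\mathbb EZ_r+\sqrt{2(r+2\mathbb EZ_r)u/n}+u/(3n)$ with probability at least $1-e^{-u}$. On this event,

$$Z_r\le C(\sqrt{r\beta}+\beta),\qquad\beta=\frac{D\log^\kappa(e/r)+u}n.\tag{14}$$

We may assume $D\le n$. Apply (14) with $r=2^{-l}$ and $u=l+\log(2/\delta)$, for all $l\ge0$. Given $g$, choose $r$ with $r/2<\max\{Pg^2,D/n\}\le r$. Writing $\Gamma=\Gamma_\kappa(D,Pg^2)$, we obtain

$$|Pg^2-P_ng^2|\le C\big(\sqrt{\Gamma\,Pg^2}+\Gamma\big).$$

The theorem follows from $|\sqrt p-\sqrt q|\le\min\{|p-q|/\sqrt p,\sqrt{|p-q|}\}$. ∎

### 3.5 Proof of Corollary 5

On Hermitian matrices $W$ of operator norm at most $1$, consider the class $F$ of functions $W\mapsto\operatorname{tr}(WX)$. Here $X$ is Hermitian, has rank at most $k$, and satisfies $\|X\|_F\le k^{-1/2}$. These functions are bounded by $1$.

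For Hermitian $Y$, put $L(Y)=\log\big(k^{-1}\operatorname{tr}(e^Y+e^{-Y})\big)>0$. The $l$-th singular value satisfies $s_l(Y)\le L(Y)+\log(k/l)$. Hence

$$\operatorname{tr}(YX)\le\Big(\frac1k\sum_{l\le k}s_l(Y)^2\Big)^{1/2}\le L(Y)+\sqrt2 .$$

By the Golden–Thompson inequality,

$$\mathbb E\operatorname{tr}e^{Y+\varepsilon aW}\le\operatorname{tr}(e^Y\cosh aW)\le e^{a^2}\operatorname{tr}e^Y.$$

For a predictable sum $Y=\sum_s\varepsilon_sa_sW_s$, it follows that $\mathbb E\,e^{-\sum a_s^2}\operatorname{tr}(e^Y+e^{-Y})\le2N$. Jensen's inequality gives $\Delta(F)\le\sqrt2+\log(2N/k)$. By Lemma 11, $D^{\rm seq}(F)\le C\log(eN/k)$.

For (ii), use (14) with $\kappa=1$, $\phi(x)=\min\{|x|,1\}$ and $r=1/(kN)$, noting that $\mathbb E\operatorname{tr}(WX)^2=\|X\|_F^2/N$.

For (i), let $H(v)$ be the block-diagonal matrix with blocks $\begin{pmatrix}0&v_l\\ \bar v_l&0\end{pmatrix}$. Then

$$\operatorname{Re}\langle a,x\rangle/K=\operatorname{tr}\big(H(a/K)H(x/2)\big).$$

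If $x$ is $k$-sparse and $\|x\|_2=k^{-1/2}$, then $H(x/2)$ has rank at most $2k$ and Frobenius norm $(2k)^{-1/2}$. Apply (14) with $r=1/(K^2k)$ to $x$ and to $ix$, and add the two estimates. ∎

## 4. Proof of Theorem 4

We build functions with $J\asymp\log(n/d)$ levels. Each level hides a mean square of order $J/n$ from the sample. If the levels could be chosen independently, $D(F)$ would grow by a factor $J$. To prevent this, the location of each level is an error-correcting encoding of all earlier choices. A fixed set of points can then exploit the freedom of only boundedly many levels at once.

**The codes.** Fix $J\ge1$. Put $Q=2^J$ and $d_j=16^{J+j}$ for $1\le j\le J$. A *word* is a sequence $w=(w_1,\dots,w_J)$ with $w_j\in[Q]^{d_j}$. Write $w_{\le l}$ for its prefix of length $l$.

We claim that there are an alphabet $\Sigma$ with $|\Sigma|\le2^{9J}$, and strings $c_j(w)\in\Sigma^{d_j}$ depending only on $w_{\le j-1}$, such that for $1\le h<j$,

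$$w_{\le j-h}\ne w'_{\le j-h}\ \Longrightarrow\ c_j(w)\text{ and }c_j(w')\text{ agree in at most }2^{-h}d_j\text{ positions.}\tag{15}$$

First let $h<j$ be a power of two. Take an alphabet of size $Q_h=2^{2h+2+\lceil J/h\rceil}$, and put $m=4^{-h}d_j$. The fraction of strings of length $d_j$ that agree with a given string in at least $m$ positions is at most

$$\big(ed_j/(mQ_h)\big)^m\le2^{-mJ/h}.$$

Greedy selection therefore gives at least $2^{mJ/h}\ge Q^{2d_{j-h}}$ strings with pairwise agreement below $m$. This is enough to encode every prefix $w_{\le j-h}$.

Combine these encodings position by position. The product alphabet over all powers of two $h\le J$ satisfies $\log_2|\Sigma|\le\sum_h(2h+3+J/h)\le9J$. For general $h$, the encoding for the power of two in $(h/2,h]$ gives (15).

**The functions.** The domain consists of the points $(j,i,\alpha,v)$ with $j\le J$, $i\le d_j$, $\alpha\in\Sigma$ and $v\in[Q]$. There are at most $2^{18J+1}$ of them. A *fibre* is a set of $Q$ points sharing $(j,i,\alpha)$.

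Let $f_w$ equal $d_j^{-1/2}$ at each point $(j,i,c_j(w)_i,w_{j,i})$, and $0$ elsewhere. Then $\sum_zf_w(z)^2=J$.

**Their complexity.** We claim that for every unit vector $(a_z)$,

$$\mathbb E\max_w\Big|\sum_z\varepsilon_za_zf_w(z)\Big|\le6.\tag{16}$$

Let $X_j(w)$ be the part of this sum at level $j$. It depends only on $w_{\le j}$. Let $b$ be the unit vector whose entries are the Euclidean norms of $a$ on the fibres. Let $v_j(w)$ be the unit vector equal to $d_j^{-1/2}$ on the fibres $(j,i,c_j(w)_i)$ and $0$ on the others. Then

$$|X_j(w)|\le\langle b,v_j(w)\rangle\le1 .$$

Call a prefix of length $l\ge1$ *heavy* if, for some $1\le h\le J-l$, it extends to a word $w$ with $\langle b,v_{l+h}(w)\rangle>2^{(1-h)/2}$. This notion does not depend on the signs.

Suppose there are $M$ such prefixes for given $l$ and $h$, and choose one extension of each. By (15), the corresponding vectors have pairwise inner products at most $2^{-h}$. Summing these vectors and pairing with $b$ gives

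$$M2^{(1-h)/2}\le\sqrt{M+M^22^{-h}}.$$

Thus $M\le2^h$, and there are at most $J2^{J+1}$ heavy prefixes in total.

For each heavy prefix, $X_1+\dots+X_l$ is a Rademacher sum of variance at most $1/d_1$. The expected maximum of their absolute values is at most $\sqrt{2\log(J2^{J+2})/d_1}\le1$.

For an arbitrary word $w$, let $l$ be the length of its longest heavy prefix, or $0$ if there is none. Then $w_{\le l+1}$ is not heavy, so

$$\sum_{j>l}|X_j(w)|\le1+\sum_{h\ge1}2^{(1-h)/2}<5.$$

This proves (16).

For points $z_1,\dots,z_m$ with repetitions, the sums $\zeta_z=\sum_{i:z_i=z}\varepsilon_i$ are independent and symmetric. Conditioning on their absolute values and applying (16) gives

$$\mathbb E\max_w\Big|\sum_i\varepsilon_if_w(z_i)\Big|\le6\,\mathbb E\|\zeta\|_2\le6\sqrt m.$$

Take $d$ disjoint copies of the domain and one extra point. Let $F$ consist of the functions that vanish at the extra point and equal $0$ or some $f_w$ on each copy. Adding the last bound over the copies and using Cauchy–Schwarz gives $D(F)\le36d$.

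**The sample.** Let $J=\lfloor\frac1{20}\log_2(n/d)\rfloor$. Give each point of each copy mass $p=J/(10n)$. These masses sum to at most $1$; put the remaining mass on the extra point.

A given point of a copy is missed by the sample with probability $(1-p)^n\ge e^{-J/5}\ge Q^{-1/2}$. Multinomial counts are negatively associated [DR]. So all points of a given fibre are sampled with probability at most $(1-Q^{-1/2})^Q\le e^{-\sqrt Q}$.

Call a copy *good* if each of its fibres has a missed point. When $n/d$ is large enough, a copy fails to be good with probability at most $2^{18J+1}e^{-\sqrt Q}\le1/4$. By Markov's inequality, at least half the copies are good with probability at least $1/2$.

On a good copy, choose $w_1,w_2,\dots$ successively so that every point $(j,i,c_j(w)_i,w_{j,i})$ is missed. This is possible because $c_j(w)$ depends only on the earlier choices. Use the zero function on the other copies. The resulting $f\in F$ vanishes on the sample, and

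$$Pf^2\ge\frac d2\,Jp=\frac{dJ^2}{20n}.\qquad∎$$
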